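\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\newcommand{\sea}{\mathfrak{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\bd}{\bar{d}}
\newcommand{\bz}{\bar{z}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\upharpoonright}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fin}{\operatorname{Fin}}

\title[A proof of Kueker's conjecture]{Saturation and categoricity in countable theories: a proof of Kueker's conjecture}
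\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  \begin{thm}\label{main-abstract}
    Let $T$ be a countable complete first-order theory with infinite models. If every uncountable model of $T$ is $\aleph_0$-saturated, then $T$ is categorical in $\aleph_0$ or in $\aleph_1$.
  \end{thm}

  This is Kueker's conjecture. It was known for stable theories, for theories with Skolem functions, and for theories interpreting an infinite linear order. The central step resembles the argument by which Vasey excluded short order properties in categorical abstract elementary classes.

  One consequence is a test for categoricity in terms of back-and-forth equivalence:

  \begin{cor}\label{bf-abstract}
    A theory $T$ as above is categorical in some infinite cardinal if and only if all its models of cardinality $\aleph_1$ are $\Ll_{\infty,\omega}$-equivalent.
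  \end{cor}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $T$ be a countable complete theory with infinite models. Two classical theorems derive saturation from categoricity. If $T$ is $\aleph_0$-categorical, then all its models are $\aleph_0$-saturated, by the theorem of Ryll-Nardzewski. If $T$ is $\aleph_1$-categorical, then all its uncountable models are saturated, by Morley \cite{morley}. In both cases every uncountable model is $\aleph_0$-saturated. Kueker conjectured that this never happens for any other reason (see \cite{buechler, hrushovski}).

The conjecture can be read as an omitting types theorem: a theory which is categorical in no infinite cardinal should have an \emph{uncountable} model omitting a type over a finite set. The difficulty is that nothing is assumed about the place of $T$ in the stability hierarchy, so no notion of independence is available at the outset. We prove the conjecture in full (Theorem \ref{main-abstract}, which is Corollary \ref{main-cor} below).

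\subsection{Earlier work}
Call $T$ a \emph{Kueker theory} if it is not $\aleph_0$-categorical and its uncountable models are all $\aleph_0$-saturated. The conjecture says that Kueker theories are $\aleph_1$-categorical. Buechler \cite{buechler} proved this for superstable theories. Hrushovski \cite{hrushovski} proved it for stable theories, for theories with Skolem functions, and for theories interpreting an infinite linear order. He also established the basic properties of an arbitrary Kueker theory: it is small, its prime models over finite sets are minimal, and almost minimal formulas are dense.

Later work recovered parts of the expected structure under other hypotheses. Shami \cite{shami} showed that a simple Kueker theory eliminates $\exists^\infty$ and has weakly minimal formulas. Tanovi\'c \cite{tanovic} showed that if $\dcl (\emptyset)$ is infinite, then a Kueker theory does not have the strict order property and strongly minimal types are dense. Together with Hrushovski's theorem, this gives the conjecture for NIP theories with infinite $\dcl (\emptyset)$. As far as we know, the conjecture remained open for simple theories, and even for theories with a strongly minimal formula.

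\subsection{Description of the proof}
A point of comparison is Vasey's proof \cite{vasey} of an implication in the opposite direction: in an abstract elementary class with amalgamation and no maximal models, the model in a categoricity cardinal above the L\"owenheim-Skolem number is saturated. Its key step \cite[Theorem 3.4]{vasey} builds on a claim of Shelah \cite[Claim 4.15]{sh394}. A failure of symmetry produces an ordered sequence which is too short to be contradictory. The sequence is placed in an Ehrenfeucht-Mostowski model, where each element has a finite support in the skeleton. A pigeonhole argument on supports makes it indiscernible in so strong a sense that it can be prolonged, and the prolonged sequence is contradictory.

Our first step has a similar outline, with a different notion of support. In a Kueker theory, \emph{any} infinite definable set $D$ can serve as the skeleton: after naming finitely many parameters, every tuple is isolated over a finite subset of $D$ (Theorem \ref{support-thm}). If $\exists^\infty$ is not eliminated, we obtain a descending chain of uniformly definable subsets of a pseudofinite set (Lemma \ref{chain-lem}). This is not yet contradictory. However we may take the skeleton to be pseudofinite as well, and then the pigeonhole principle makes the chain indiscernible over all supports at once (Lemma \ref{extract-lem}). Its members now lie in a single isolated type, inside which every chain can be prolonged. This is impossible in a pseudofinite set, so $\exists^\infty$ is eliminated (Theorem \ref{elim-thm}).

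Two further omitting types arguments give a strongly minimal set (Theorem \ref{sm-thm}). Finally we use that set as the skeleton and prove that $T$ is $\omega$-stable (Theorem \ref{stable-thm}), so that Buechler's theorem applies. All three steps use a descending chain condition for definable equivalence relations on an isolated type (Lemma \ref{dcc}).

\subsection{Applications}
In Section \ref{applications-sec} we deduce Corollary \ref{bf-abstract}. We also show that, outside the $\aleph_0$-categorical case, $\aleph_0$-saturation of the models of size $\aleph_1$ implies full saturation of all uncountable models.

\subsection{Notes}
We assume familiarity with prime models, imaginaries and Morley rank, as in \cite{tz}. Apart from textbook material, the only result used without proof is Fact \ref{buechler-fact}. In particular we take the idea of finite supports from \cite{vasey}, but none of its theorems.

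Several other ideas are borrowed. Lemmas \ref{chain-principle}, \ref{minimal-lem} and \ref{am-lem} are versions of observations in \cite{hrushovski}, proved here in the form we need. Types finitely satisfiable in a set of constants are the main tool of \cite{tanovic}. The Baire category argument in Lemma \ref{dcc} is in the style of Newelski's work on small theories \cite{newelski}. The third claim in the proof of Theorem \ref{stable-thm} is the known fact that generically stable types have strong germs \cite{hhm, acp}, and we include its proof.

\section{Prime models and finite supports}

Until Corollary \ref{main-cor}, $T$ is a Kueker theory. We work in a monster model $\sea = \sea^{\mathrm{eq}}$, so finite tuples are elements, and $\acl$, $\dcl$ and models include imaginaries. The letters $A$ and $B$ always denote \emph{finite} sets. ``Definable'' means definable with parameters. For a definable set $Y$ and a model $M$, we write $Y (M)$ for $Y \cap M$. A \emph{code} of $Y$ is a canonical parameter for it.

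Naming finitely many constants preserves being a Kueker theory. By the Ehrenfeucht-Mostowski theorem, some uncountable model realizes only countably many types over $\emptyset$. That model is $\aleph_0$-saturated, so $T$ is small: $S (A)$ is countable for every $A$. Hence the isolated types over $A$ are dense, and there is a prime model $M_A$ over $A$. If $A \subseteq B \subseteq M_A$, then $M_A$ is also prime over $B$. Since $T$ is not $\aleph_0$-categorical, there is a nonisolated type over every $A$.

We say that $c$ is \emph{isolated over $A$} if $\tp (c / A)$ is isolated. The set of realizations of such a type is an \emph{atom over $A$}.

\begin{remark}\label{trans-rmk}
  The pair $bc$ is isolated over $A$ if and only if $b$ is isolated over $A$ and $c$ is isolated over $Ab$. Also, if $b$ is isolated over $Aa$ and $c$ is isolated over $Ab$, then some consistent formula over $Aa$ implies $\tp (c / A)$. Hence some $A$-conjugate of $c$ is isolated over $Aa$.
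\end{remark}

From now on, the saturation hypothesis is used through the induction principle of Lemma \ref{chain-principle}.

\begin{defin}
  \
  \begin{enumerate}
  \item A class $\G$ of finite tuples is \emph{hereditary over $A$} if it is invariant under $\Aut (\sea / A)$, contains the empty tuple, and contains every $c$ which is isolated over $Ab$ for some $b \in \G$. A \emph{$\G$-set} is a set all of whose finite tuples are in $\G$.
  \item An element $x \notin \acl (B)$ is \emph{quasi-isolated over $B$} if there is a $B$-definable set $U$ such that $U \setminus \acl (B)$ is the set of realizations of $\tp (x / B)$. We call $U$ a \emph{witness}.
  \end{enumerate}
\end{defin}

Every infinite $B$-definable set contains an element quasi-isolated over $B$. Indeed its nonalgebraic types over $B$ form a nonempty countable compact space, which has an isolated point.

\begin{lem}\label{chain-principle}
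  Let $\G$ be hereditary over $A$. Each of the following conditions implies that $\G$ contains all finite tuples.
  \begin{enumerate}
  \item\label{cp-1} For every countable model $N \supseteq A$ which is a $\G$-set, there is $x \notin N$ such that $N \cup \{x\}$ is a $\G$-set.
  \item\label{cp-2} There is an infinite $A$-definable set $D$ such that $nx \in \G$ whenever $n \in \G$ and $x \in D$ is quasi-isolated over $An$.
  \end{enumerate}
\end{lem}
\begin{proof}
  First, every countable $\G$-set $I \supseteq A$ is contained in a countable model which is a $\G$-set. To see this, write $I$ as an increasing union of finite sets $B_j \supseteq A$, and embed $M_{B_j}$ into $M_{B_{j + 1}}$ over $B_j$. The direct limit can be placed in $\sea$ over $I$, and each of its tuples is isolated over some $B_j$.

  Under (\ref{cp-1}), we can therefore build a strictly increasing continuous chain of length $\omega_1$ of countable models which are $\G$-sets. Its union is an uncountable model and a $\G$-set. It realizes every type over $A$, so every tuple is in $\G$.

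  We show that (\ref{cp-2}) implies (\ref{cp-1}). Let $n_0 \subseteq n_1 \subseteq \ldots$ be finite tuples exhausting $N$. Choose inductively $x_j$ quasi-isolated over $An_j$ with witness $U_j$, so that $D \supseteq U_0 \supseteq U_1 \supseteq \ldots$. The types $\tp (x_j / An_j)$ are nonalgebraic and increasing. Any realization $x$ of their union is as required.
\end{proof}

\begin{lem}\label{minimal-lem}
  \
  \begin{enumerate}
  \item\label{min-1} If $x \notin M_A$, then some finite tuple from $M_A \cup \{x\}$ is not isolated over $A$.
  \item\label{min-2} Let $\R$ be a nonempty family of pairs $(B, Y)$, where $A \subseteq B \subseteq M_A$ and $Y$ is an infinite atom over $B$. Then there are $(B, Y) \in \R$ and $B'$ with $B \subseteq B' \subseteq M_A$ such that no $Y' \subseteq Y$ satisfies $(B', Y') \in \R$.
  \end{enumerate}
\end{lem}
\begin{proof} \
  \begin{enumerate}
  \item Let $\G$ be the class of tuples isolated over $A$. Every countable model containing $A$ which is a $\G$-set is isomorphic to $M_A$ over $A$. So a counterexample $x$ would give condition (\ref{cp-1}) of Lemma \ref{chain-principle}, and all types over $A$ would be isolated.
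  \item Otherwise there are $(B_j, Y_j) \in \R$ for $j < \omega$ such that the $B_j$ increase to $M_A$ and the $Y_j$ decrease. Take $x \in \bigcap_j Y_j$. It is isolated and nonalgebraic over each $B_j$, contradicting (\ref{min-1}). \qedhere
  \end{enumerate}
\end{proof}

\begin{defin}
  An infinite $B$-definable set $X$ is \emph{almost minimal over $B$} if $X (M_B) \subseteq \acl (B)$ and all elements of $X \setminus \acl (B)$ have the same type over $B$. Note that $X \cap \acl (B)$ is then infinite.
\end{defin}

\begin{lem}\label{am-lem}
  Every infinite $A$-definable set $D$ has a subset which is almost minimal over some $B \supseteq A$.
\end{lem}
\begin{proof}
  There are $B$ with $A \subseteq B \subseteq M_A$ and an infinite $B$-definable $Y \subseteq D$ such that $Y (M_A) \subseteq \acl (B)$. Indeed, if $D$ contains no infinite atom over $A$, take $B = A$ and $Y = D$. Otherwise apply Lemma \ref{minimal-lem}(\ref{min-2}) to the infinite atoms contained in $D$. Now let $X \subseteq Y$ be a witness for an element of $Y$ quasi-isolated over $B$.
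\end{proof}

The next lemma combines smallness with the minimality of prime models.

\begin{lem}[Chain condition]\label{dcc}
  Let $Y$ be an atom over $A$. There is no infinite strictly decreasing chain of $A$-definable equivalence relations on $Y$.
\end{lem}
\begin{proof}
  Suppose that $\seq{E_k : k < \omega}$ is such a chain. As $Y$ is an atom, \emph{every} $E_k$-class contains at least two $E_{k + 1}$-classes. Let $\Delta$ be the space of decreasing sequences $\beta = \seq{\beta_k : k < \omega}$, where $\beta_k$ is an $E_k$-class meeting $M_A$. A basic open set is obtained by prescribing one $\beta_k$. Then $\Delta$ is a nonempty Polish space without isolated points.

  Let $A \subseteq B \subseteq M_A$, and let $t \in S (B)$ concentrate on $Y$. Let $\Delta_t$ be the set of $\beta \in \Delta$ such that $t$ is realized in $\bigcap_k \beta_k$. By compactness, $\Delta_t$ is closed. For $t, t' \in S (B)$, the sets $\Delta_t$ and $\Delta_{t'}$ are equal or disjoint. Indeed if they meet, then some realization of $t$ is $\bigcap_k E_k$-equivalent to a realization of $t'$. By conjugating over $B$, this holds for every realization of $t$, and symmetrically for $t'$.

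  Let $\R$ consist of the pairs $(B, Z)$ such that $Z \subseteq Y$ is an atom over $B$ and $\Delta_Z$ has nonempty interior. Such a $Z$ is infinite, and $(A, Y) \in \R$. Take $(B, Z) \in \R$ and $B \subseteq B' \subseteq M_A$. The set $\Delta_Z$ is the union of the countably many $\Delta_t$ with $t \in S (B')$ concentrating on $Z$. By the Baire category theorem, one such $\Delta_t$ contains a basic open set, given say by the class $\beta_k$. Then $\beta_k \cap Z$ is nonempty and $M_A$-definable, so it contains some $y \in M_A$. Let $Z' \subseteq Z$ be the atom of $y$ over $B'$. The sequence of classes of $y$ lies in both $\Delta_t$ and $\Delta_{Z'}$. Thus $\Delta_{Z'} = \Delta_t$ and $(B', Z') \in \R$. This contradicts Lemma \ref{minimal-lem}(\ref{min-2}).
\end{proof}

\begin{cor}\label{code-cor}
  Let $\F$ be a family of $B$-definable sets and let $c$ be isolated over $B$.
  \begin{enumerate}
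  \item\label{code-1} There is a finite tuple $e \in \dcl (Bc)$ of codes of subsets of finite products of members of $\F$ such that $\tp (c / Be)$ is isolated and implies $\tp (c / B \cup \bigcup \F)$.
  \item\label{code-2} Suppose also that $Y$ is $B$-definable, $Y (M_B) \subseteq \bigcup \F$, and $c \in M_B$ is a code of a subset of some $Y^k$. Then $c \in \dcl (Be)$.
  \end{enumerate}
\end{cor}
\begin{proof} \
  \begin{enumerate}
  \item Each formula $\delta (x, \bz)$ over $B$ and each product $F$ of members of $\F$ give a $B$-definable equivalence relation on the atom of $c$, namely $\delta (x, F) = \delta (x', F)$. There are countably many of these, so by Lemma \ref{dcc} finitely many of them imply all the others. Let $e$ list codes of the corresponding sets $\delta (c, F)$. Any $c' \equiv_{Be} c$ is equivalent to $c$ under those finitely many relations, hence under all of them. The type $\tp (c / Be)$ is isolated by Remark \ref{trans-rmk}.
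  \item Note that $e \in M_B$. If $c' \in M_B$ realizes $\tp (c / Be)$, then $c$ and $c'$ code $M_B$-definable subsets of $Y^k$ with the same points in $M_B$. So $c' = c$. Thus the formula isolating $\tp (c / Be)$ has only one solution. \qedhere
  \end{enumerate}
\end{proof}

\begin{remark}\label{alg-rmk}
  Let $\F$ be the family of finite $\emptyset$-definable sets, so that $e \in \acl (\emptyset)$. We obtain:
  \begin{enumerate}
  \item\label{alg-1} If $c$ is isolated over $B$, then some formula over $B \cup \acl (\emptyset)$ isolates $\tp (c / B \cup \acl (\emptyset))$.
  \item\label{alg-2} If $X$ is almost minimal over $\emptyset$, then every $M_\emptyset$-definable subset of $X^k$ is $\acl (\emptyset)$-definable.
  \end{enumerate}
\end{remark}

We now show that every tuple has a finite support in a prescribed definable set. This plays the role that universality of an Ehrenfeucht-Mostowski model plays in \cite{vasey}.

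\begin{thm}[Finite supports]\label{support-thm}
  Let $D$ be an $A$-definable set such that $D \cap \acl (A)$ is infinite. For every $c$ there is a finite tuple $\bd$ from $D$ such that $c$ is isolated over $A \bd$.
\end{thm}
\begin{proof}
  Let $\G$ be the class of tuples $c$ for which there is such a $\bd$. By Remark \ref{trans-rmk}, it is hereditary over $A$. We verify condition (\ref{cp-1}) of Lemma \ref{chain-principle}.

  Put $C := D \cap \acl (A)$. For $I \supseteq A$, call $x \in D \setminus C$ \emph{free over $I$} if $\tp (x / I)$ is finitely satisfiable in $C$. Free elements exist because $C$ is infinite, and the type of a free element extends to the type of a free element over any larger set.

  \underline{Claim 1}: If $x$ is free over $B \supseteq A$ and $n$ is isolated over $B$, then $x$ is free over $Bn$.

  \underline{Proof of Claim 1}: Suppose that $x$ lies in a $Bn$-definable set disjoint from $C$. The union of the $B$-conjugates of this set is $B$-definable, since $n$ is isolated over $B$. It is disjoint from $C$, since $C$ is invariant. It contains $x$, a contradiction. $\dagger_{\text{Claim 1}}$

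  \underline{Claim 2}: Suppose that $nm \in \G$, $nx \in \G$, and $x$ is free over $An$. Then there is $x' \equiv_{An} x$ which is free over $Anm$ and satisfies $nmx' \in \G$.

  \underline{Proof of Claim 2}: Choose $\bd_1$ from $D$ and a formula $\chi_1$ isolating $\tp (nm / A \bd_1)$. Replacing $x$ by an $An$-conjugate, assume that $x$ is free over $An \bd_1$. Choose $\bd_2$ from $D$ and a formula $\chi_2$ isolating $\tp (nx / A \bd_2)$. The formula $\chi_1 (u, v) \land \chi_2 (u, x)$ is satisfied by $nm$. So it has a solution $n^\ast m^\ast$ which is isolated over $A \bd_1 \bd_2 x$.

  As $x \in D$, we have $n^\ast m^\ast x \in \G$. Since $n^\ast m^\ast$ satisfies $\chi_1$, it is isolated over $A \bd_1$, so $x$ is free over $A n^\ast m^\ast$ by Claim 1. Moreover $n^\ast m^\ast \equiv_A nm$ and $n^\ast x \equiv_A nx$. Let $x'$ be the image of $x$ under an automorphism over $A$ taking $n^\ast m^\ast$ to $nm$. $\dagger_{\text{Claim 2}}$

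  Let $N \supseteq A$ be a countable model which is a $\G$-set. Start with an element free over $A$, which is in $\G$ because it is in $D$. Apply Claim 2 repeatedly along an enumeration of $N$, and let $x$ realize the union of the resulting types. Then $N \cup \{x\}$ is a $\G$-set and $x$ is free over $N$. In particular $x \notin N$.
\end{proof}

\section{Extracting indiscernibles and failure of the order property}

Recall that $T$ \emph{eliminates $\exists^\infty$} if for each formula $\varphi (x, y)$, in any sorts, the finite sets of the form $\varphi (\sea, b)$ have bounded size. This is unaffected by naming constants. In this section we show that it holds in every Kueker theory. We start by using a failure to produce a pseudofinite skeleton.

\begin{lem}\label{skeleton-lem}
  Assume that $T$ does not eliminate $\exists^\infty$. There are a formula $\varphi (x, y)$ and a type $t (y) \in S (\emptyset)$ such that, writing $D_b := \varphi (\sea, b)$:
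  \begin{enumerate}
  \item\label{sk-1} $t$ is finitely satisfiable in $\Fin := \{b \in M_\emptyset : D_b \text{ is finite}\}$.
  \item If $b$ realizes $t$, then $D_b \cap \acl (b)$ is infinite.
  \end{enumerate}
\end{lem}
\begin{proof}
  Take $\varphi$ with finite instances of unbounded size. Such instances exist over $M_\emptyset$. By compactness there is $b$ such that $D_b$ is infinite and $\tp (b)$ is finitely satisfiable in $\Fin$. By Lemma \ref{am-lem}, $D_b \cap \acl (bn)$ is infinite for some $n$. Add dummy variables for $n$ to $\varphi$ and let $t := \tp (bn)$. Condition (\ref{sk-1}) is preserved, as one sees by quantifying the new variables existentially.
\end{proof}

We keep the notation $t$, $D_b$, $\Fin$ in the next proofs.

\begin{lem}[Extraction]\label{extract-lem}
  Assume that $T$ does not eliminate $\exists^\infty$. Let $\seq{v_i : i < \omega}$ be a sequence of elements of one sort. There are a finite set $B$ and a sequence $\seq{v_i' : i < \omega}$ such that:
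  \begin{enumerate}
  \item\label{ex-1} Every formula over $\emptyset$ true of all increasing tuples from $\seq{v_i : i < \omega}$ is true of all increasing tuples from $\seq{v_i' : i < \omega}$.
  \item $\seq{v_i' : i < \omega}$ is indiscernible over $B$.
  \item $v_0'$ is isolated over $B$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Consider the following conditions on $b$ and $\seq{v_i' : i < \omega}$: $b$ realizes $t$, (\ref{ex-1}) holds, and for every formula $\delta$ and all increasing tuples $\bar{v}$, $\bar{w}$ of the appropriate length from the new sequence,
  \[
  \forall \bd \in D_b \ \big(\delta (\bar{v}, b, \bd) \leftrightarrow \delta (\bar{w}, b, \bd)\big).
  \]
  These conditions are first-order. To satisfy finitely many of them, first choose $b \in \Fin$ satisfying the relevant part of $t$. As $D_b$ is finite, Ramsey's theorem then gives a suitable subsequence of $\seq{v_i : i < \omega}$. By compactness all the conditions can be met, and then $\seq{v_i' : i < \omega}$ is indiscernible over $\{b\} \cup D_b$. By Theorem \ref{support-thm}, $v_0'$ is isolated over $B := b \bd$ for some $\bd$ from $D_b$.
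\end{proof}

\begin{defin}
  Let $P$ be a definable set.
  \begin{enumerate}
  \item $P$ has the \emph{minimal condition} if every nonempty definable family of subsets of $P$ has a minimal member under inclusion. Here a definable family is one of the form $\{\psi (\sea, v) : v \in V\}$ with $V$ definable.
  \item $P$ has the \emph{strict order property} if there are a formula $\psi (x, v)$ and a sequence $\seq{v_i : i < \omega}$ such that $P \supseteq \psi (\sea, v_0) \supsetneq \psi (\sea, v_1) \supsetneq \ldots$.
  \end{enumerate}
\end{defin}

\begin{remark}
  In a general theory the two properties are compatible, since the chain need not be a definable family. An example is a nonstandard initial segment in a model of true arithmetic.
\end{remark}

\begin{thm}\label{op-thm}
  Assume that $T$ does not eliminate $\exists^\infty$. If $P$ is $\emptyset$-definable and has the minimal condition, then $P$ does \emph{not} have the strict order property.
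\end{thm}
\begin{proof}
  Suppose that $\psi$ and $\seq{v_i : i < \omega}$ witness the strict order property. Apply Lemma \ref{extract-lem} and let $V$ be the atom of $v_0'$ over $B$. Then $v_1' \in V$ and $\psi (\sea, v_1') \subsetneq \psi (\sea, v_0') \subseteq P$. All members of $V$ are conjugate to $v_0'$ over $B$. Hence $\{\psi (\sea, v) : v \in V\}$ is a definable family of subsets of $P$ without a minimal member.
\end{proof}

On the other hand, the same assumption produces chains.

\begin{lem}\label{chain-lem}
  Assume that $T$ does not eliminate $\exists^\infty$. If $X$ is almost minimal over $\emptyset$, then $X$ has the strict order property.
\end{lem}
\begin{proof}
  Let $M := M_\emptyset$ and fix $a \in X \setminus \acl (\emptyset)$. Choose $b$ realizing $t$ such that $\tp (b / Ma)$ is finitely satisfiable in $\Fin$. By Theorem \ref{support-thm}, $a$ is isolated over $b \bd$ for some $\bd$ from $D_b$. By Remark \ref{alg-rmk}(\ref{alg-1}), there are $e \in \acl (\emptyset)$ and a formula $\psi (x, c)$, where $c := b \bd e$, which is true of $a$ and implies $\tp (a / \acl (\emptyset))$.

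  The type $\tp (c / Ma)$ is finitely satisfiable in $M$. Indeed $e \in M$, and if $\rho (b, \bd)$ holds for a formula $\rho$ over $Ma$, then some $b' \in \Fin$ satisfies $\exists \bd' \in D_{b'} \, \rho (b', \bd')$. The finite set $D_{b'}$ is contained in $M$, so the witnesses are in $M$.

  Let $Z$ be an $\acl (\emptyset)$-definable set with $a \in Z \subseteq X$. Then $a \in \psi (\sea, c) \subseteq Z$. By finite satisfiability there is $v \in M$ such that $a \in \psi (\sea, v) \subseteq Z$. By Remark \ref{alg-rmk}(\ref{alg-2}), $\psi (\sea, v)$ is $\acl (\emptyset)$-definable. It has a point in $M$, which is algebraic and so different from $a$. Removing this point leaves an $\acl (\emptyset)$-definable set $Z'$ with $a \in Z' \subsetneq \psi (\sea, v)$. Starting from $Z = X$ and iterating, we get the desired chain.
\end{proof}

\begin{thm}\label{elim-thm}
  $T$ eliminates $\exists^\infty$.
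\end{thm}
\begin{proof}
  Suppose not, and let $P := D_b$ for a realization $b$ of $t$. Then $P$ is infinite. The minimal condition for $D_y$ is expressed by a set of formulas in $y$, each of which holds on $\Fin$. So $P$ has the minimal condition. By Lemma \ref{am-lem}, we can name finitely many constants so that $P$ is $\emptyset$-definable and has a subset which is almost minimal over $\emptyset$. The new theory is a Kueker theory which does not eliminate $\exists^\infty$, and $P$ still has the minimal condition. In this theory, Lemma \ref{chain-lem} contradicts Theorem \ref{op-thm}.
\end{proof}

\section{Finding a strongly minimal set}

An almost minimal set might still split into infinite pieces over $\acl (\emptyset)$ without end. We first show that it is weakly minimal, and then find a piece that does not split.

\begin{lem}\label{wm-lem}
  Let $X$ be almost minimal over $\emptyset$ and let $C := X \cap \acl (\emptyset)$.
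  \begin{enumerate}
  \item\label{wm-1} Let $R \subseteq X \times X$ be definable, with $R (\sea, y)$ finite for every $y$. Then $R (x, \sea)$ is infinite for only finitely many $x$.
  \item\label{wm-2} Every infinite definable subset of $X$ meets $C$. In particular, an element of $X$ which is isolated over some $B$ is algebraic over $B$.
  \item\label{wm-3} Every definable subset of $X$ differs by a finite set from an $\acl (\emptyset)$-definable set.
  \end{enumerate}
\end{lem}
\begin{proof} \
  \begin{enumerate}
  \item By Theorem \ref{elim-thm}, being a counterexample is a first-order property of the parameters of $R$. So if there is a counterexample, there is one over $M_\emptyset$. By Remark \ref{alg-rmk}(\ref{alg-2}) it has finitely many conjugates, and their union is a $\emptyset$-definable counterexample $R$. The set of $x$ with $R (x, \sea)$ infinite is $\emptyset$-definable and infinite. It therefore contains infinitely many pairwise nonconjugate elements $c_i \in C$. Fix $y \in X \setminus C$. Each $R (c_i, \sea)$ contains an element outside $C$, which is a conjugate of $y$. So $R (\sea, y)$ contains a conjugate of each $c_i$ and is infinite, a contradiction.

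  \item Let $\G$ be the class of $n$ such that every infinite $n$-definable subset of $X$ meets $C$. It contains the empty tuple. It is hereditary over $\emptyset$: if $c$ is isolated over $n$ and a $c$-definable set misses $C$, then the union of its $n$-conjugates is $n$-definable and misses $C$.

    We verify condition (\ref{cp-2}) of Lemma \ref{chain-principle}. Let $n \in \G$ and let $x \in X$ be quasi-isolated over $n$, with witness $U \subseteq X$. Suppose that $nx \notin \G$. Then there is an $n$-definable $R \subseteq U \times X$ such that $R (x, \sea)$ is infinite and misses $C$. The same holds of $R (x', \sea)$ for every $x' \in U \setminus \acl (n)$. So for $c \in C$, the set $R (\sea, c)$ is contained in $\acl (n)$ and hence is finite. Thus
    \[
    W := \{y \in X : R (\sea, y) \text{ is infinite}\}
    \]
    misses $C$. By Theorem \ref{elim-thm} it is $n$-definable, so it is finite because $n \in \G$. Now $R \setminus (X \times W)$ contradicts (\ref{wm-1}).

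    For the last sentence, an atom which meets $C$ consists of conjugates of an algebraic element, so it is finite.

  \item Fix a formula $\chi (x, v)$ implying $x \in X$. Call $v$ and $v'$ equivalent if $\chi (\sea, v)$ and $\chi (\sea, v')$ have finite symmetric difference. By Theorem \ref{elim-thm}, this equivalence relation is $\emptyset$-definable. By (\ref{wm-2}), the class of $v$ is determined by $\chi (\sea, v) \cap C$. So there are at most $2^{\aleph_0}$ classes, and by compactness there are finitely many. Each class then meets $M_\emptyset$. Apply Remark \ref{alg-rmk}(\ref{alg-2}). \qedhere
  \end{enumerate}
\end{proof}

\begin{thm}\label{sm-thm}
  Every infinite definable set has a strongly minimal subset.
\end{thm}
\begin{proof}
  By Lemma \ref{am-lem}, after naming constants it is enough to consider a set $X$ which is almost minimal over $\emptyset$. Fix $a \in X \setminus \acl (\emptyset)$. Let $q$ be the type over $a$ of some realization of $\tp (a / \acl (\emptyset))$ outside $\acl (a)$. Every realization of $q$ is equivalent to $a$ under all $\emptyset$-definable finite equivalence relations, so it realizes $\tp (a / \acl (\emptyset))$. By Lemma \ref{wm-lem}(\ref{wm-2}), $q$ is not isolated.

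  Let $\G$ be the class of $n$ such that no realization of $q$ is isolated over $an$. By Remark \ref{trans-rmk} it is hereditary over $\{a\}$. It contains no realization of $q$. By Lemma \ref{chain-principle}(\ref{cp-2}), there are $n \in \G$ and $x \in X$, quasi-isolated over $an$ with witness $U$, such that some realization $y$ of $q$ is isolated over $anx$. By Lemma \ref{wm-lem}(\ref{wm-2}), $y \in \acl (anx)$. As $n \in \G$, $y \notin \acl (an)$.

  Choose a formula $\psi$ over $an$ such that $\psi (\sea, x)$ is the atom of $y$ over $anx$ and $\psi (\sea, x')$ is finite for every $x'$. Let
  \[
  Z := X \cap \bigcup_{x' \in U} \psi (\sea, x').
  \]
  This set is $an$-definable and contains $y$, so it is infinite. An element of $Z \setminus \acl (an)$ lies in $\psi (\sea, x')$ for some $x' \in U \setminus \acl (an)$. It therefore realizes $q$, and hence $\tp (a / \acl (\emptyset))$. Thus every $\acl (\emptyset)$-definable set meets $Z$ in a finite or cofinite set. By Lemma \ref{wm-lem}(\ref{wm-3}), $Z$ is strongly minimal.
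\end{proof}

\section{Saturation and categoricity}

It remains to pass from one strongly minimal set to the whole theory. Call a definable set \emph{ranked} if it has ordinal Morley rank, computed in $\sea$. Call an element \emph{ranked over $B$} if it belongs to a ranked $B$-definable set. We use the following standard facts, none of which needs $T$ to be stable. Items (\ref{rk-2}) and (\ref{rk-3}) are local stability theory, applied to the formulas $u \in F \land \rho (u, v)$, which are stable when $F$ is ranked. See \cite[Chapter 1]{pillay} and \cite{tz}, and for the last item \cite[Section 2.2]{simon}.

\begin{fact}\label{rank-fact} \
  \begin{enumerate}
  \item\label{rk-1} A definable set is ranked if and only if, over each countable set, only countably many complete types are consistent with it. Ranked sets are closed under definable subsets, finite unions, finite products and definable images.
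  \item\label{rk-2} Let $F$ be ranked and $B$-definable. The codes of the members of a $B$-definable family of subsets of $F$ form a ranked $B$-definable set. In particular, a code of any definable subset of $F$ is ranked over $B$.
  \item\label{rk-3} Let $M$ be a model and let $s (u) \in S (M)$ contain a formula defining a ranked set. Then $s$ has a global extension $\tilde{s}$ which is definable over $M$ and finitely satisfiable in $M$. For each formula $\rho (u, v)$ there is $k < \omega$ such that any instance of $\rho$ belonging to $\tilde{s}$ fails for at most $k$ terms of a Morley sequence of $\tilde{s}$ over $M$.
  \item\label{rk-4} A global type which is definable over a model and finitely satisfiable in it commutes with itself. Thus its finite Morley sequences remain Morley sequences when permuted.
  \end{enumerate}
\end{fact}

\begin{remark}\label{rank-rmk}
  Suppose that $ec$ is isolated over $B$, $e$ is ranked over $B$, and $c$ is ranked over $Be$. Then $ec$, and hence $c$, is ranked over $B$. To see this, count the types in the atom of $ec$ over a countable set, first for $e$ and then for $c$, and use Fact \ref{rank-fact}(\ref{rk-1}).
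\end{remark}

\begin{thm}\label{stable-thm}
  $T$ is $\omega$-stable.
\end{thm}
\begin{proof}
  By Theorem \ref{sm-thm} and Lemma \ref{am-lem}, we may name constants so that there is a $\emptyset$-definable strongly minimal set $X$ with $X \cap \acl (\emptyset)$ infinite. Theorem \ref{support-thm} then applies to $X$ over every finite set. Suppose for a contradiction that $T$ is not $\omega$-stable.

  \underline{Claim 1}: After naming finitely many more constants, and writing $M := M_\emptyset$, there are an infinite atom $Y$ over $\emptyset$ and $n \in M$ such that:
  \begin{enumerate}
  \item[(a)] Every element of $Y (M)$ is ranked over $n$.
  \item[(b)] For $y \in Y$, every element of $\acl (y)$ which lies in a ranked $\acl (\emptyset)$-definable set belongs to $\acl (\emptyset)$.
  \end{enumerate}

  \underline{Proof of Claim 1}: Every $c$ lies in an atom over some finite tuple $\bd$ from $X$. Over a countable set there are countably many types of such tuples $\bd$, and over each $\bd$ there are countably many atoms. So if all atoms over finite sets were ranked, $T$ would be $\omega$-stable. Hence there is an unranked atom over some $A$. Apply Lemma \ref{minimal-lem}(\ref{min-2}) to the unranked atoms. We get $B$ with $A \subseteq B \subseteq M_A$, an unranked atom $Y_0$ over $B$, and $n \in M_A$ such that every element of $Y_0 (M_A)$ is ranked over $Bn$.

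  Take $y \in Y_0 (M_A)$ and apply Corollary \ref{code-cor}(\ref{code-1}) to $y$ and the family of all ranked $B$-definable sets. This gives $e \in \dcl (By)$, which is ranked over $B$ by Fact \ref{rank-fact}(\ref{rk-2}). Let $Y$ be the atom of $y$ over $Be$. By Remark \ref{rank-rmk}, $Y$ is unranked, so it is infinite. If $c \in \dcl (By)$ is ranked over $Be$, then it is ranked over $B$ by the same remark. So $\tp (y / Be)$ implies $\tp (y / Bc)$, and therefore $c \in \dcl (Be)$.

  Now name $Be$. Then (a) holds. For (b), it suffices to consider the chosen $y$. An element as in (b) is ranked over $\emptyset$, by taking the union of the conjugates of the ranked set. So the code of its finite orbit over $y$ is ranked over $\emptyset$ and belongs to $\dcl (y)$. We have just seen that this code is then in $\dcl (\emptyset)$. $\dagger_{\text{Claim 1}}$

  Let $S_Y (M)$ be the space of complete types over $M$ concentrating on $Y$.

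  \underline{Claim 2}: There is a nonalgebraic $r \in S_Y (M)$ with a global extension $\tilde{r}$ such that:
  \begin{enumerate}
  \item[(i)] $\tilde{r}$ is definable over a finite subset of $\acl (\emptyset)$ and commutes with itself.
  \item[(ii)] For each formula $\chi (y, v)$ there is $k < \omega$ such that any instance of $\chi$ belonging to $\tilde{r}$ fails for at most $k$ terms of a Morley sequence of $\tilde{r}$.
  \end{enumerate}

  \underline{Proof of Claim 2}: Let $\F$ be the family of ranked $n$-definable sets. By (a) and Corollary \ref{code-cor}(\ref{code-2}), a code of an $M$-definable subset of $Y$ is definable from $n$ and an element ranked over $n$. So it belongs to $\bigcup \F$.

  Let $r \in S_Y (M)$ be arbitrary, and let $z$ realize it. By Theorem \ref{support-thm}, $z$ is isolated over $n \bd$ for some $\bd$ from $X$. Apply Corollary \ref{code-cor}(\ref{code-1}) to $z$ and $\F$ over $n \bd$, obtaining $e$. The tuple $\bd e$ is ranked over $n$. Let $\psi (y, u)$ be a formula over $n$ such that $\psi (y, \bd e)$ isolates $\tp (z / n \bd e)$, and let $s (u) := \tp (\bd e / M)$. The formula $\psi (y, \bd e)$ implies $\tp (z / \bigcup \F)$, so by the previous paragraph it implies $r$. Thus $r$ is determined by the pair $(\psi, s)$. By Fact \ref{rank-fact}(\ref{rk-1}) there are only countably many such pairs, so $S_Y (M)$ is countable.

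  Take $\tilde{s}$ as in Fact \ref{rank-fact}(\ref{rk-3}), and define
  \[
  \chi (y, v) \in \tilde{r} \quad \Longleftrightarrow \quad \forall y \, \big(\psi (y, u) \rightarrow \chi (y, v)\big) \in \tilde{s}.
  \]
  For every $v \in M$, the type $s$ says that $\psi (\sea, u)$ is nonempty and is either contained in or disjoint from $\chi (\sea, v)$. As $\tilde{s}$ is definable over $M$, it says the same for every $v \in \sea$. So $\tilde{r}$ is a complete global extension of $r$, definable over $M$. If $\chi (y, v) \in \tilde{r}$, then there is $u' \in M$ with $\emptyset \neq \psi (\sea, u') \subseteq \chi (\sea, v)$, and $\psi (\sea, u')$ has a point in $M$. So $\tilde{r}$ is finitely satisfiable in $M$, and it commutes with itself.

  Choose inductively $u_i$ realizing $\tilde{s} \rest M u_{<i} z_{<i}$ and $z_i \in \psi (\sea, u_i)$. Then $\seq{u_i : i < \omega}$ and $\seq{z_i : i < \omega}$ are Morley sequences of $\tilde{s}$ and $\tilde{r}$. Since all Morley sequences of $\tilde{r}$ have the same type over $\emptyset$, (ii) follows from Fact \ref{rank-fact}(\ref{rk-3}).

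  It remains to choose $r$. The nonalgebraic types in $S_Y (M)$ form a nonempty countable compact space on which $\Aut (M)$ acts. Let $r$ be a point of maximal Cantor-Bendixson rank in this space, so that its orbit is finite. The codes of the defining formulas of $r$ then have finite orbits under $\Aut (M)$. As $M$ is atomic and homogeneous, they are algebraic. Some finite tuple $a$ of these codes distinguishes $r$ from its other conjugates. Then $\Aut (M / a)$ fixes $r$, so all the codes are in $\dcl (a)$. $\dagger_{\text{Claim 2}}$

  Name the algebraic parameters in (i), so that $\tilde{r}$ is $\emptyset$-definable. This changes neither the prime model $M$ nor statement (b). Let $z$ realize $r$, and fix any $w \in M$. We will show that $z$ is isolated over $w$. Since $z \notin M$, this will contradict Lemma \ref{minimal-lem}(\ref{min-1}).

  By Theorem \ref{support-thm}, there are $\bd \in X^\ell$ and a formula $\theta (y, w, \bd)$ isolating $\tp (z / w \bd)$. By Remark \ref{trans-rmk} we may discard coordinates and assume that $\bd$ is algebraically independent over $w$. For arbitrary $y$ and $v$ in the sorts of $z$ and $w$, let $f (y, v)$ be the code of $\{\bar{x} \in X^\ell : \theta (y, v, \bar{x})\}$. By Fact \ref{rank-fact}(\ref{rk-2}), $f$ is a $\emptyset$-definable function into a ranked $\emptyset$-definable set $R$. Define
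  \[
  v \sim v' \quad \Longleftrightarrow \quad \big(f (y, v) = f (y, v')\big) \in \tilde{r}.
  \]
  This is a $\emptyset$-definable equivalence relation. Let $\Omega$ be its set of classes and let $g \in \Omega$ be the class of $w$. Let $k$ be a bound as in (ii) for both the formula $f (y, v) = f (y, v')$ and its negation.

  \underline{Claim 3}: $f (z, w) \in \dcl (zg)$.

  \underline{Proof of Claim 3}: Otherwise some automorphism fixes $z$ and $g$ and moves $f (z, w)$. Let $w'$ be the image of $w$. Then $w' \equiv w$, $w' \sim w$, $z$ realizes both $\tilde{r} \rest w$ and $\tilde{r} \rest w'$, and $f (z, w) \neq f (z, w')$.

  Let $\bz = \seq{z_0, \ldots, z_k}$ be a Morley sequence of $\tilde{r}$ over $w_0 := w$. We build $w_1, \ldots, w_{k + 1}$ such that for each $i \le k$:
  \begin{itemize}
  \item $z_i w_i w_{i + 1} \equiv z w w'$.
  \item $\seq{z_j : j \neq i}$ is a Morley sequence over $z_i w_i w_{i + 1}$.
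  \item $\bz$ is a Morley sequence over $w_{i + 1}$.
  \end{itemize}
  Suppose that $w_i \equiv w$ is given and $\bz$ is a Morley sequence over $w_i$. Then $z_i w_i \equiv zw$, so some $w_{i + 1}$ satisfies the first condition. As $\tilde{r}$ commutes with itself, $\seq{z_j : j \neq i}$ is a Morley sequence over $z_i w_i$. So the second condition can be arranged by moving $w_{i + 1}$ over $z_i w_i$. Since $z_i$ realizes $\tilde{r} \rest w_{i + 1}$, the third follows by commuting again.

  By construction $w_i \sim w_{i + 1}$, and $f (z_j, w_i) = f (z_j, w_{i + 1})$ if and only if $j \neq i$. Hence $w_0 \sim w_{k + 1}$, but $f (z_j, w_0) \neq f (z_j, w_{k + 1})$ for all $j \le k$. This contradicts the choice of $k$. $\dagger_{\text{Claim 3}}$

  \underline{Claim 4}: $f (z, w) \in \acl (w)$.

  \underline{Proof of Claim 4}: Fix a Morley sequence $\seq{z_0, \ldots, z_k}$ of $\tilde{r}$. By the choice of $k$, if $f (z_j, v) = f (z_j, v')$ for all $j \le k$, then $v \sim v'$. So $\Omega$ is a definable image of a definable subset of $R^{k + 1}$, and it is ranked. By Claim 3, there is a $\emptyset$-definable partial function $h$ with values in $R$ such that $f (z, w) = h (z, g)$. The graph of $h (z, \cdot)$ is a $z$-definable subset of the ranked set $\Omega \times R$. By Fact \ref{rank-fact}(\ref{rk-2}) and (b), its code is in $\acl (\emptyset)$. Therefore $f (z, w) \in \acl (g) \subseteq \acl (w)$. $\dagger_{\text{Claim 4}}$

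  By Claim 4, the set $\{\bar{x} \in X^\ell : \theta (z, w, \bar{x})\}$ is $\acl (w)$-definable. It contains $\bd$, so by strong minimality it contains every tuple in $X^\ell$ which is algebraically independent over $w$. Thus $z$ satisfies
  \[
  \exists^\infty x_1 \in X \ldots \exists^\infty x_\ell \in X \ \theta (y, w, x_1, \ldots, x_\ell),
  \]
  which is a first-order formula over $w$. Let $z'$ be any solution of it, and take $\bd' \in X^\ell$ algebraically independent over $wz'$. Then $\theta (z', w, \bd')$ holds and $\bd' \equiv_w \bd$, so $z' \equiv_w z$. Hence $z$ is isolated over $w$, which gives the desired contradiction.
\end{proof}

We finish by quoting the superstable case.

\begin{fact}[Buechler \cite{buechler}]\label{buechler-fact}
  Let $T$ be a countable complete superstable theory with infinite models. If every uncountable model of $T$ is $\aleph_0$-saturated, then $T$ is categorical in $\aleph_0$ or in $\aleph_1$.
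\end{fact}

\begin{cor}[Kueker's conjecture]\label{main-cor}
  Let $T$ be a countable complete theory with infinite models. If every uncountable model of $T$ is $\aleph_0$-saturated, then $T$ is categorical in $\aleph_0$ or in $\aleph_1$.
\end{cor}
\begin{proof}
  If $T$ is not $\aleph_0$-categorical, then it is a Kueker theory. By Theorem \ref{stable-thm} it is $\omega$-stable, hence superstable. Apply Fact \ref{buechler-fact}.
\end{proof}

\section{Applications}\label{applications-sec}

In this section, $T$ is any countable complete theory with infinite models.

\subsection{Back-and-forth equivalence}
Together with Morley's theorem, the next result gives Corollary \ref{bf-abstract}.

\begin{cor}\label{bf-cor}
  The following are equivalent:
  \begin{enumerate}
  \item\label{bf-1} $T$ is categorical in $\aleph_0$ or in $\aleph_1$.
  \item\label{bf-2} Every model of $T$ of cardinality $\aleph_1$ is $\aleph_0$-saturated.
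  \item\label{bf-3} Any two models of $T$ of cardinality $\aleph_1$ are $\Ll_{\infty, \omega}$-equivalent.
  \end{enumerate}
\end{cor}
\begin{proof}
  That (\ref{bf-1}) implies (\ref{bf-2}) was recalled in the introduction. Conversely, an uncountable model omitting a type over a finite set has an elementary submodel of cardinality $\aleph_1$ containing that set. So (\ref{bf-2}) gives the hypothesis of Corollary \ref{main-cor}, and (\ref{bf-1}) follows.

  Any two $\aleph_0$-saturated models of $T$ are back-and-forth equivalent, so (\ref{bf-2}) implies (\ref{bf-3}). Assume (\ref{bf-3}). Then all models of cardinality $\aleph_1$ realize the same types over $\emptyset$, so each realizes all of them. One such model realizes only countably many, so $T$ is small. Hence $T$ has an $\aleph_0$-saturated model of cardinality $\aleph_1$. Back-and-forth equivalence preserves $\aleph_0$-saturation, so (\ref{bf-2}) holds.
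\end{proof}

\subsection{A saturation transfer}

\begin{cor}
  If $T$ is not $\aleph_0$-categorical, then exactly one of the following holds:
  \begin{enumerate}
  \item Some model of cardinality $\aleph_1$ omits a type over a finite subset.
  \item Every uncountable model is saturated.
  \end{enumerate}
\end{cor}
\begin{proof}
  The two conditions are incompatible. If the first fails, then $T$ is $\aleph_1$-categorical by Corollary \ref{bf-cor}, so the second holds by \cite{morley}.
\end{proof}

\end{document}
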